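\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\p{\partial}
\def\ex{{\sf e}}
\def\cs{{\mathfrak c}_s}
\def\BN{\mathcal N}
\def\BD{\mathcal D}
\def\BP{\mathcal P}
\def\BG{\mathcal G}
\def\BK{\mathcal K}
\def\BE{\mathcal E}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\lin{{\rm lin}}
\def\rem{{\rm rem}}
\def\carre{\hfill$\Box$\medskip}
\def\pf{\noindent{\it Proof.} }
\def\step#1{\medskip\noindent{\bf Step #1.} }
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Rigidity at arbitrary energy for the subsonic travelling waves\\
of non-integrable Nonlinear Schr\"odinger Equations in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
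We prove a Liouville theorem, with no restriction on the size of the solution,
for the one dimensional Nonlinear Schr\"odinger Equation with nonzero condition
at infinity. It holds for the nonlinearities in a fixed neighbourhood of the
Gross--Pitaevskii one, which contains the pure powers near the cubic power. A
finite energy solution that sends no energy to the right of a subsonic line,
either in the past or in the future, is a travelling wave. Hence there are no
breathers and no bound clusters of dark solitons in the corresponding range of
speeds, whatever their energy. We deduce that every solution converges locally,
along a sequence of times, to a travelling wave or a constant on any path with
speed in that range. We also give a criterion for its decomposition into
travelling waves in a subsonic cone.
\end{abstract}

\section{Introduction}

We are interested in the large solutions of
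\begin{equation}\tag{NLS}
i\p_t\Psi+\p_x^2\Psi+\Psi f(|\Psi|^2)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
such that $|\Psi|\to1$ as $|x|\to+\infty$. This is the standard model for dark
solitons in optical fibres and in elongated condensates. We normalize $f(1)=0$
and $f'(1)=-1$, so that the speed of sound is $\cs=\sqrt2$. The conserved energy is
$$
E(\Psi)=\int_\R e\,dx,\qquad e=|\p_x\Psi|^2+F(|\Psi|^2),\qquad
F(\varrho)=\int_\varrho^1f .
$$
The choice $f_0(\varrho)=1-\varrho$ gives the Gross--Pitaevskii equation, which
is completely integrable \cite{ZS}.

\subsection{The travelling waves and their role in the dynamics}

A travelling wave of speed $c$ is a solution $U_c(x-ct)$, where
\begin{equation}\tag{TW$_c$}
U_c''-icU_c'+U_cf(|U_c|^2)=0 .
\end{equation}
Small oscillations of the background move at least as fast as sound, and finite
energy travelling waves are never supersonic. One therefore expects that only
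travelling waves survive inside the sound cone. This requires that (NLS) has no
other coherent structure, such as a breather or a cluster of solitons that stay
together forever.

Near one travelling wave, much is known. Orbital stability for a general $f$ is
governed by the slope of the momentum, by the works of Z.~Lin \cite{Lin} and
D.~Chiron \cite{Ch}. For $f_0$, asymptotic stability is due to F.~B\'ethuel,
P.~Gravejat and D.~Smets \cite{BGS2,GS}; see \cite{KM,HM} for other proofs.
J.~Berthoumieu \cite{Be} has obtained it for a general $f$ and speeds close to
$\cs$. The proofs in \cite{BGS2,GS,Be} follow Y.~Martel and F.~Merle \cite{MM}.
They rest on a Liouville theorem: a localized solution \emph{which stays close
to a travelling wave} is a travelling wave.

Far from a travelling wave, the asymptotic results that we know of use inverse
scattering, and thus concern $f_0$ only (see \cite{CJ}, the account in
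\cite{HZ}, and \cite{Fr} for the Korteweg--de Vries equation). Virial identities
exclude breathers under conditions on the conserved quantities \cite{AC}. Our
purpose is to remove the closeness assumption from the Liouville theorem, for
equations which are not integrable.

\subsection{The Liouville theorem}

Let $g(z)=zf(|z|^2)$, $g_0(z)=zf_0(|z|^2)$, and
$$
\Pi(\varrho)=-\varrho f(\varrho)-F(\varrho)-(\varrho-1).
$$
Thus $\Pi$ is the pressure minus its tangent at $\varrho=1$. For $f_0$, we have
$F=\Pi=(\varrho-1)^2/2$. We make the following assumption.

\medskip
\noindent$(\mathcal A_{\Lambda,\e})$ The map $g$ is of class $\mathcal C^2$ on
$\C$, $\|g-g_0\|_{\mathcal C^2(|z|\le1/\e)}\le\e$, and
$$
|D^2g(z)|\le\Lambda(1+|z|)^{3/2},\qquad
\min(F,\Pi)(\varrho)\ge\Lambda^{-1}\min\big(|\varrho-1|^2,|\varrho-1|^{3/2}\big).
$$

With a fixed $\Lambda$, this holds for $f(\varrho)=(1-\varrho^\nu)/\nu$ when
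$\nu$ is close to $1$, that is for the defocusing equation
$iu_t+u_{xx}=|u|^{2\nu}u$. It also holds when $g-g_0$ is small in
$\mathcal C^2(\C)$. The Cauchy problem is locally well posed in the energy space
\cite{Ga} (see also Theorem~1 in \cite{Ch}). The solutions are global, since the
energy bounds the $L^\infty$ norm. The waves $U_c$ are described in
Lemma~\ref{waves}.

\begin{theorem}\label{main}
Let $0<c_0<\cs$ and $\Lambda\ge1$. There exists $\e>0$, depending only on $c_0$
and $\Lambda$, with the following property. Assume $(\mathcal A_{\Lambda,\e})$,
let $|c|\le c_0$, and let $\Psi$ be a finite energy solution of {\rm(NLS)} such that
\begin{equation}\label{nonrad}
\lim_{|t|\to+\infty}\int_{ct+\mu|t|}^{+\infty}e(t,x)\,dx=0
\qquad\text{for every }\mu>0 .
\end{equation}
Then $\Psi$ is constant, or $\Psi(t,x)=\ex^{i\phi_0}U_c(x-ct-x_0)$ for some
$\phi_0,x_0\in\R$.
\end{theorem}

The main point is that $\e$ does not depend on the energy. The equation is
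fixed, and the statement covers all of its solutions. No perturbation of the
integrable dynamics can describe a solution of energy much larger than $1/\e$,
which may contain many solitons and large oscillations. Note also that nothing
is assumed on the left of the line $x=ct$. By reflection, the two sides may be
exchanged. In the language of the channels of energy of \cite{DKM}, every other
solution opens a channel on each side of the line. Two special cases are immediate.

\begin{corollary}\label{breather}
Let $f$ be as in Theorem~\ref{main} and $|c|\le c_0$. A finite energy solution
is a constant or a travelling wave of speed $c$ in each of the following cases:\\
$(i)$ $\Psi(t+T,x+cT)=\ex^{i\phi_0}\Psi(t,x)$ for some $T>0$ and $\phi_0\in\R$;\\
$(ii)$ $\int_{|x-ct|\ge r(t)}e(t,x)\,dx\to0$ as $|t|\to+\infty$, for some
$r(t)=o(|t|)$.
\end{corollary}

The next consequence concerns arbitrary initial data.

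\begin{corollary}\label{attract}
Let $f$ be as in Theorem~\ref{main}, let $\Psi$ be any finite energy solution,
and let $t\mapsto x(t)$ be $c_0$-Lipschitz. There exist $t_n\to+\infty$ such that
$\Psi(t_n+t,x(t_n)+x)$ converges locally uniformly in $\R^2$ to a constant or to
a travelling wave. The limit is not constant if, for some $R$,
$\liminf_{t\to+\infty}\sup_{|x-x(t)|\le R}\big||\Psi|-1\big|>0$.
\end{corollary}

\subsection{Decomposition in a subsonic cone}

Convergence along the whole flow holds as soon as the solution is eventually
small in one direction and stays away from zero on one side of that direction.

\begin{theorem}\label{resol}
Let $0<c_0<\cs$ and $\Lambda\ge1$. There exist $\delta,\e>0$, depending only on
$c_0$ and $\Lambda$, with the following property. Assume
$(\mathcal A_{\Lambda,\e})$, and let $\Psi$ be a finite energy solution such
that, for some $-c_0<v_1<v_2<c_0$,
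\begin{equation}\label{quiet}
\limsup_{t\to+\infty}\sup_{v_1t\le x\le v_2t}\big||\Psi|^2-1\big|<\delta,
\qquad
\liminf_{t\to+\infty}\inf_{x\ge v_1t}|\Psi|>0 .
\end{equation}
Then there exist $n\ge0$, subsonic speeds $w_1\le\dots\le w_n$ and $\mathcal C^1$
paths $y_1,\dots,y_n$ such that, as $t\to+\infty$, $\dot y_k\to w_k$,
$y_{k+1}-y_k\to+\infty$, $\Psi(t,y_k(t)+\cdot)\to U_{w_k}$ locally uniformly up
to a phase factor, and
$$
\sup_{|x|\le c_0t}\Big||\Psi(t,x)|^2-1-\sum_{k=1}^n
\big(|U_{w_k}(x-y_k(t))|^2-1\big)\Big|\to0 .
$$
\end{theorem}

A solution which resolves on the whole line into travelling waves and uniformly
decaying radiation satisfies \eqref{quiet} for suitable $v_1,v_2$. We do not
prove that every solution satisfies it (see section~\ref{open}).

\subsection{Scheme of the proof}

We follow the rightmost point $X(t)$ at which the solution is not small, and we
show that $X$ is convex up to a bounded error. One fact is used twice: the
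density solves a linear wave equation with a \emph{nonnegative} source. First,
it gives bounds near $X(t)$ which do not depend on the energy
(section~\ref{bounds}). We can then let $\e\to0$ and identify the leading part
of the solution, wherever $X$ fails to be convex, as one soliton
(section~\ref{integrable}). Second, it shows that whatever lies behind this
soliton pushes it forward, and that this force dominates the recoil due to
radiation (section~\ref{force}).

The wave equation is the acoustic analogy of M.~J.~Lighthill \cite{Li}, which we
combine with the test function method of \cite{MP}. The monotonicity of the
momentum comes from \cite{BGS1}, as an analogue of the monotonicity formula of
\cite{MM}. Exponential weights for the linearized equation go back to R.~Pego and
M.~Weinstein \cite{PW}; for their smoothing effect in this context, see
\cite{BGS2}. Section~\ref{integrable} uses the classical theory of Weyl disks
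and reflectionless operators (see \cite{Re,FLLZ}). The repulsion of two dark
solitons is derived formally in \cite{KK}.

\section{Conservation laws and travelling waves}\label{prelim}

We fix $c_0<c_1<c_2<c_3<\sqrt2$. The constants denoted by $K$, or implicit in
$\lesssim$ and $\approx$, depend only on these speeds and on $\Lambda$. Those
which also depend on the energy are denoted by $K_E$. We fix a smooth
nondecreasing $\theta$ with $\theta=0$ in $\R_-$ and $\theta=1$ in $[1,+\infty)$.

Let $\varrho=|\Psi|^2$, $\eta=\varrho-1$ and $j=2\,\Im(\bar\Psi\Psi_x)$. In the
sense of distributions,
\begin{equation}\label{hydro}
\eta_t+j_x=0,\qquad j_t+\p_x(2\eta-\eta_{xx}+N)=0,\qquad
N=4|\Psi_x|^2+2\Pi(\varrho)\ge0 .
\end{equation}
Where $\Psi=\sqrt\varrho\,\ex^{i\phi}$ does not vanish, the momentum density
$m=\eta j/(2\varrho)=j/2-\phi_x$ satisfies $m_t+J_x=0$, with
$$
J=\tfrac12(2\eta-\eta_{xx}+N)+\phi_t=J_0-H_{xx},\quad
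J_0=\frac{(2\varrho-1)j^2+(2\varrho+1)\eta_x^2}{4\varrho^2}-\eta f-F,\quad
H=\frac{\eta-\ln\varrho}2 .
$$
Hence, for a weight $W(t,x)$,
\begin{equation}\label{mom}
\frac d{dt}\int Wm=\int W_xJ+W_tm .
\end{equation}
As in \cite{BGSS}, if $W$ has compact support, then $\Psi$ may vanish in an
interval where $W=1$. In that case $\int Wm$ stands for $\int Wj/2+\int W_x\phi$,
with determinations of $\phi$ on the support of $W_x$ which are continuous in time.

The quadratic part of $J_0-wm$ is $j^2/4-w\eta j/2+\eta^2/2+3\eta_x^2/4$, which
is positive definite for $|w|<\sqrt2$. We may therefore fix small $\delta,b_0>0$
such that, for $\e$ small,
\begin{equation}\label{pos}
J_0-wm-b_0^2H\gtrsim\eta^2+\eta_x^2+j^2\approx e
\qquad\text{if }|\eta|\le\delta,\ |w|\le c_3 .
\end{equation}
Since $J_0-wm$ is a polynomial of degree two in $(j,\eta_x)$, we may also require
the following. For $|\eta|\le\delta$, the first order Taylor remainder of
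$J_0-wm$ at a sufficiently small value of $(\eta,j,\eta_x)$ controls the square
of the increment, even after subtracting $b_0^2$ times the remainder of $H$. We
set $\kappa=\kappa(c)=\sqrt{2-c^2}$ and assume $\delta<\kappa(c_3)^2/4$ and
$b_0<\kappa(c_3)/2$. The function $\Phi(x)=(1+\ex^{-b_0x})^{-1}$ satisfies
$|\Phi'''|\le b_0^2\Phi'$.

For $f_0$, the travelling waves are
$U_c^0=(\kappa\tanh(\kappa x/2)+ic)/(\kappa+ic)$.

\begin{lemma}\label{waves}
For $\e$ small, there is a $\mathcal C^1$ family $(U_c)_{|c|\le c_2}$ of
solutions of {\rm(TW$_c$)} such that $U_c(+\infty)=1$, $\eta_c=|U_c|^2-1$ is even,
$j_c=c\eta_c$, and, for $|x|\ge1$,
$$
-\eta_c\approx{\rm sgn}(x)\eta_c'\approx\ex^{-\kappa|x|},\qquad
|U_c'|+|U_c''|\lesssim\ex^{-\kappa|x|},\qquad
|\p_cU_c'|+|\p_c\eta_c|\lesssim|x|\ex^{-\kappa|x|}.
$$
As $\e\to0$, $U_c$, $U_c'$ and $\p_cU_c$ converge uniformly to the corresponding
functions for $f_0$. The momentum
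$P(c)=\int j_c/2-[\arg U_c]_{-\infty}^{+\infty}$, with a determination continuous
in $c$, satisfies $-P'(c)\approx1$.
\end{lemma}

\pf Solve (TW$_c$) with $V(0)=ir$, $V'(0)=\sqrt{F(r^2)}$ and
$c=2r\sqrt{F(r^2)}/(1-r^2)$. For $f_0$, we get $c=\sqrt2r$ and
$V=(\kappa\tanh(\kappa x/2)+ic)/\sqrt2$. For $\e$ small, $c$ and $V$ are
$\mathcal C^1$-close in $r$ to these functions, locally uniformly in $x$. The
first integrals $j=c\eta$ and $|V'|^2=F$ give, for $x\ge1$,
$$
\eta'=-\eta\,(4\varrho F/\eta^2-c^2)^{1/2},\qquad \phi'=c\eta/(2\varrho).
$$
The square root is $\mathcal C^1$-close to $(\kappa^2+2\eta)^{1/2}$ and equals
$\kappa$ at $\eta=0$. The estimates follow by quadrature and symmetry, and we set
$U_c=V/V(+\infty)$. Finally, $P$ converges in $\mathcal C^1$ to
$\pi-2\arctan(c/\kappa)-c\kappa$, whose derivative is $-2\kappa$. \carre

We fix $K_0$ such that $|\eta_c|<\delta$ for $|x|\ge K_0-1$ and $|c|\le c_2$.
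Note that $|\eta_c(0)|>\delta$.

\section{Bounds independent of the energy}\label{bounds}

\begin{definition}
A {\rm front} for a finite energy solution $\Psi$ is a $c_2$-Lipschitz function
$X:\R\to\R$ such that, for every $t$:\\
{\rm(F1)} $|\eta(t,x)|\le\delta$ for $x\ge X(t)$;\\
{\rm(F2)} $\int_{t-3}^{t+3}\int_{X(t)+R}^{+\infty}e\,dx\,ds\le K_*\ex^{-b_0R}$
for every $R\ge10$;\\
{\rm(F3)} for every $\ell>0$, there is $s\in[t-\ell,t+\ell]$ such that
$X(s)=X(t)+c_2|s-t|$, and either $|s-t|=\ell$ or $|\eta(s,X(s))|\ge\delta$.
\end{definition}

The constant $K_*$ is fixed by the next proof, and does not depend on the energy.

\begin{lemma}\label{front}
A nonconstant solution satisfying \eqref{nonrad} has a front $X$ with
$X(t)\le ct+o(|t|)$ as $|t|\to+\infty$.
\end{lemma}

\pf Assume first that $|\eta|\ge\delta$ somewhere, and let
\begin{equation}\label{defX}
X(t)=\sup\{x-c_2|t-s|\,:\ |\eta(s,x)|\ge\delta\}.
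\end{equation}
By \eqref{nonrad} and the Sobolev embedding, these points $(s,x)$ satisfy
$x\le cs+o(|s|)$, and $x$ is bounded from above when $s$ is bounded. The supremum
is thus attained, and $X(t)\le ct+o(|t|)$. Property (F1) is clear. For (F3), move
from $t$ towards the time at which the supremum is attained.

Let $t_*\in\R$ and $x_*\ge X(t_*)+R$. We apply \eqref{mom} with
\begin{equation}\label{V}
W=\theta(x-X(t))\,\Phi(x-x_*-c_3|t-t_*|).
\end{equation}
The terms in which one derivative falls on $\theta$ add up to
$\int\theta'\Phi(J_0-\dot Xm)\ge0$. The other terms containing derivatives of
$\theta$ involve only $H$, which is bounded by (F1). Hence \eqref{pos} gives
\begin{equation}\label{kato}
\frac d{dt}\int Wm\ge\frac1K\int\theta\,\Phi'e-K\ex^{-b_0R-b_0(c_3-c_2)|t-t_*|}.
\end{equation}
By \eqref{nonrad}, $\int Wm\to0$ as $t\to\pm\infty$. Integration in time bounds
the integral of $e$ over $[t_*-3,t_*+3]\times[x_*,x_*+1]$ by $K\ex^{-b_0R}$.
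Summation gives (F2).

If $|\eta|<\delta$ everywhere, the same computation without $\theta$ gives $e=0$. \carre

\begin{proposition}\label{univ}
Let $b_1=b_0/4$. If $\Psi$ has a front $X$, then, after multiplying $\Psi$ by a
constant of modulus one,
\begin{equation}\label{univest}
\sup_{t\in\R}\big\|\ex^{bx}\big(\Psi(t,X(t)+x)-1\big)\big\|_{H^{7/4}(\R)}\le K_b
\qquad\text{for every }0<b\le b_1,
\end{equation}
where $K_b$ does not depend on the energy.
\end{proposition}

\pf All the estimates are local in time, so we work near $t=0$ and assume $X(0)=0$.

\step1 By \eqref{hydro}, $\eta_{tt}-2\eta_{xx}+\eta_{xxxx}=N_{xx}$. We test this
equation with $\varpi(t)^6\ex^{bx}$, where $0<b<b_0/2$ and $\varpi$ is a cutoff
supported in $(-3,3)$ and equal to $1$ in $[-2,2]$. This is allowed by (F2) and
the finiteness of the energy. We obtain
$$
b^2\iint\varpi^6\ex^{bx}N\lesssim\iint\varpi^4\ex^{bx}|\eta| .
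$$
The region $x\ge10$ contributes at most $K_b$ to the right-hand side, by (F2).
For $x\le10$, we use $|\eta|\lesssim1+N^{2/3}$ and Young's inequality to absorb
$N$. Together with (F2), this gives
$\int_{-2}^2\int\ex^{bx}N\le K_b$ for every $0<b<b_0$.

In particular, $\Psi(t,\cdot)$ has a limit $\Psi_\infty(t)$ of modulus one at
$+\infty$, for almost every $t$. Translating the equation to $+\infty$ shows that
$\Psi_\infty'=0$, and we may assume $\Psi_\infty=1$. Let $v=\Psi-1$. By Hardy's
inequality, $\|\ex^{bx}v\|_{L^2_tH^1_x}\le K_b$ on $[-2,2]$ for $0<b\le b_1$. The
equation $\varrho_t=-j_x$, tested with $\ex^{bx}(1-\theta(x-10))$, then gives
$\sup_{|t|\le2}\int_{x\le10}\ex^{bx}\varrho\le K_b$.

\step2 Let $\varpi$ now be supported in $(-2,2)$ and $V=\varpi(t)\ex^{bx}v$. Then
$$
iV_t+(\p_x-b)^2V=G,\qquad G=\ex^{bx}\big(i\varpi'v-\varpi g(\Psi)\big).
$$
We take the Fourier transform in $x$, and integrate forward in time for $k<0$ and
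backward for $k>0$. This gives
$|\hat V(t,k)|\le\int\ex^{-2b|k||t-s|}|\hat G(s,k)|\,ds$, whence
\begin{equation}\label{smooth}
\|V(t)\|_{H^{r+\gamma}}\le K_b\int|t-s|^{-\gamma}\|G(s)\|_{H^r}\,ds,
\qquad0\le\gamma<1 .
\end{equation}
We have $|g(\Psi)|\lesssim|v|+|v|^{7/2}$ and
$|\p_xg(\Psi)|\lesssim(1+|v|)^{5/2}|v_x|$, and $v$ is bounded for $x\ge10$. At
each stage below, the bounds hold for all $b\in(0,b_1]$ and near all times. The
weight in a product may thus be shared among its factors.

By Step~1 and the Gagliardo--Nirenberg inequality,
$\ex^{bx}v\in L^4_tL^\infty(x\le10)$, hence $G\in L^{8/5}_tL^2$. As $5/14<3/8$,
\eqref{smooth} bounds $V$ in $L^\infty_tH^{5/14}\subset L^\infty_tL^7$. Then
$G\in L^\infty_tL^2$, so that $V\in L^\infty_tH^{3/4}\subset L^\infty_{t,x}$. Then
$G\in L^2_tH^1$, so that $V\in L^\infty_tH^{5/4}$. Finally $G\in L^\infty_tH^1$,
so that $V\in L^\infty_tH^{7/4}$. \carre

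By \eqref{univest}, the equation and interpolation, we have for $|s-t|\le1$
\begin{equation}\label{point}
|\Psi(t,x)-1|+|\Psi_x(t,x)|+\frac{|\Psi(t,x)-\Psi(s,x)|}{|t-s|^{1/2}}
\le K_b\,\ex^{-b(x-X(t))}.
\end{equation}
When $f=f_0$, iterating \eqref{smooth} shows that any solution satisfying
\eqref{univest}, even of infinite energy, satisfies it in every $H^r$.

\section{The integrable limit}\label{integrable}

The limits which we shall meet as $\e\to0$ may have infinite energy and may be
unbounded at $-\infty$. We classify them directly.

\begin{proposition}\label{GP}
Let $|c|<\sqrt2$, and let $\psi$ be a smooth solution in $\R^2$ of
$i\psi_t-ic\psi_x+\psi_{xx}+(1-|\psi|^2)\psi=0$. Assume that, for every
$0<b\le b_1$, each derivative of $\psi-1$ of order $\ge0$ is $O(\ex^{-bx})$
uniformly in $\R^2$. Then $\psi=1$ or $\psi=U_c^0(\cdot-y_0)$ for some $y_0\in\R$.
\end{proposition}

\pf Let $q=\psi/\sqrt2$ and $q_0=1/\sqrt2$. The equation is the compatibility
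condition ${\sf A}_t-{\sf B}_x+[{\sf A},{\sf B}]=0$ of the system $Y_x={\sf A}Y$,
$Y_t={\sf B}Y$, where \cite{ZS}
$$
{\sf A}=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix},\qquad
{\sf B}=(2\lambda+c){\sf A}+
\begin{pmatrix}-i\eta/2&iq_x\\-i\bar q_x&i\eta/2\end{pmatrix}.
$$
Let ${\sf A}_0$ be the value of ${\sf A}$ for $q=q_0$. We write
$\lambda=q_0(\zeta+\zeta^{-1})/2$, $k=q_0(\zeta-\zeta^{-1})/2$ and
$\Omega=ik(2\lambda+c)$.

\step1 {\it The solution on the right.} The Volterra equation from $+\infty$
defines a solution $Y^+(\zeta)$ of $Y_x={\sf A}Y$, analytic in
$\{\zeta\ne0,\ \Im k>-b_1/2\}$, such that $\ex^{-ikx}Y^+\to(1,i\zeta)$ as
$x\to+\infty$. The convergence is uniform in $t$ and locally uniform in $\zeta$.
If $\Im k>0$, then $Y^+_t-({\sf B}-\Omega)Y^+$ solves $Y_x={\sf A}Y$ and is
$o(\ex^{ikx})$, so it vanishes. By analyticity, $Y^+_t=({\sf B}-\Omega)Y^+$ for
all $\zeta$. Unless stated otherwise, for $\lambda\notin\R$ we choose the $\zeta$
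with $\Im k>0$.

\step2 {\it The solution on the left.} Let $\Im\lambda>0$, the other case being
symmetric. For a solution of $Y_x={\sf A}Y$, the function $h=|Y_1|^2-|Y_2|^2$
satisfies $h_x=2\,\Im\lambda\,|Y|^2$. In particular, $h<0$ for $Y^+$. For $y<x$,
let $D(t,x;y)$ be the set of lines obtained by transporting the cone $\{h\ge0\}$
from $y$ to $x$. These sets are compact and decrease as $y\to-\infty$. If $Y(y)$
is a unit vector of the cone, then
$$
h(x)\ge\ex^{2\Im\lambda(x-y-1)}h(y+1),\qquad
h(y+1)\ge\frac{\Im\lambda}{K(1+\Im\lambda+\sup_{[y,y+1]}|q|)} .
$$
Wronskians are constant and $q$ grows subexponentially. Hence $D(t,x;y)$ has
diameter $O(\ex^{-\Im\lambda|y|})$, and shrinks to a line $\ell(t,x,\lambda)$.
This line is analytic in $\lambda$ and invariant under $Y_x={\sf A}Y$.

It is also invariant under $Y_t={\sf B}Y$. Indeed, let $t'$ be close to $t$, and
define $y<0$ by $|t'-t|=\ex^{-\Im\lambda|y|/2}$. Since ${\sf B}$ grows
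subexponentially, transport from $(t,y)$ to $(t',y)$ keeps the vector $(1,0)$ in
the cone. By compatibility, transport from $(t,x)$ to $(t',x)$ then maps a point
of $D(t,x;y)$ into $D(t',x;y)$. It therefore maps $\ell(t,x)$ to within
$O(|t'-t|^2)$ of $\ell(t',x)$, which proves the claim.

Integrating $h_x$ over $[x-1,x]$, we find that
$h\ge\min(1,\Im\lambda)|Y|^2/K(x)$ on $\ell(t,x)$, uniformly in $t$. Let
$\mathbb P$ be the projection onto $Y^+$ along $\ell$, and let
$\BG=k(2\mathbb P-1)$. Then
\begin{equation}\label{green}
\BG_x=[{\sf A},\BG],\qquad
\|\mathbb P\|\le K(x)\big(1+|\Im\lambda|^{-1}\big)
\qquad(t\in\R,\ \lambda\notin\R).
\end{equation}
Let $Y^-\in\ell$ be normalized by $\det(Y^+,Y^-)=1$. For fixed large $x$, it is a
solution, bounded for $t\in\R$, of
\begin{equation}\label{dich}
Y_t=({\sf B}+\Omega)Y,\qquad\det(Y^+,Y)=1 .
\end{equation}

\step3 {\it Analytic continuation.} For fixed large $x$, write a solution of
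\eqref{dich} as $Y=(0,1/Y_1^+)+\beta Y^+$. Then
$\beta_t=2\Omega\beta+{\sf B}_{12}/(Y_1^+)^2$, and the last term is bounded in
$t$. When $\Re\Omega\ne0$, \eqref{dich} has therefore exactly one bounded
solution, and this solution is analytic in $\zeta$.

If $\lambda_0\in(-q_0,q_0)$ and $\lambda_0\ne-c/2$, then $\Omega(\lambda_0)$ is
real and nonzero. So $Y^-$ and $\BG$ extend analytically near $\lambda_0$.

Let now $\lambda_0$ be real with $|\lambda_0|>q_0$, and take near $\lambda_0$ the
branch $\zeta$ with $|\zeta|>1$. A multiple of $Y^+(1/\zeta)$ is a bounded
solution of \eqref{dich}, since $\det(Y^+(\zeta),Y^+(1/\zeta))=i(1/\zeta-\zeta)$.
For $\Im\lambda>0$, $\ell$ is thus spanned by $Y^+(1/\zeta)$ where
$\Re\Omega\ne0$, and then everywhere by continuity. For $\Im\lambda<0$, the roles
of $\zeta$ and $1/\zeta$ are exchanged. This exchange turns $k$ into $-k$ and
$\mathbb P$ into $1-\mathbb P$, so it leaves $\BG$ unchanged. Hence $\BG$ is
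analytic near $\lambda_0$, and there $i\BG\to{\sf A}_0$ as $x\to+\infty$.

These continuations, obtained for large $x$, hold for all $x$ by \eqref{green}.

\step4 {\it Conclusion.} An analytic function bounded by $M/|\Im\lambda|$ in a
disc of radius $r$ with real centre is $O(M/r)$ at the centre, because the square
root of its modulus is subharmonic. By \eqref{green}, $\BG$ has thus removable
singularities at $\pm q_0$, where $k$ vanishes. It has at most a simple pole at
$-c/2$, and polynomial growth. Consequently,
${\sf R}={\sf B}-i(2\lambda+c)\BG$ is a traceless polynomial in $\lambda$, of
bounded degree. Its coefficients tend to $0$ as $x\to+\infty$, and
$$
{\sf R}_x-[{\sf A},{\sf R}]={\sf A}_t .
$$
The right-hand side is off-diagonal and independent of $\lambda$. Suppose that
${\sf R}\ne0$, and let ${\sf R}_n\lambda^n$ be its leading term. The terms of
order $\lambda^{n+1}$ show that ${\sf R}_n$ is diagonal. The diagonal terms of
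order $\lambda^n$ then give $\p_x{\sf R}_n=0$, so that ${\sf R}_n=0$. Hence
${\sf R}=0$ and $\psi_t=0$.

Thus $\psi$ solves (TW$_c$) and tends to $1$ at $+\infty$. It follows that
$j=c\eta$ and $\eta'^2=\eta^2(\kappa^2+2\eta)$. The branch $\eta>0$ blows up at a
finite point, and the conclusion follows. \carre

\section{The linearized equation in a weighted space}\label{linear}

From now on, $b=\min(b_1,\kappa(c_2))/100$. Given $|w|\le c_1$, we set
$$
a=\tfrac78\kappa(w),\qquad\omega(x)=\min(\ex^{ax},\ex^{bx}),
$$
and we denote by $L^2_\omega$, $H^1_\omega$ the spaces with weight $\omega$. In
this section, $U=U_w^0$ and $\dot U=\p_wU_w^0$. Let
$$
L\xi=\xi_{xx}-iw\xi_x+(1-2|U|^2)\xi-U^2\bar\xi,\qquad\text{so that}\qquad
LU'=0,\quad L\dot U=iU' .
$$
Let $Z_1=\theta'U'$ and $Z_2=\theta'\dot U$, and let $\langle\cdot,\cdot\rangle$
be the real $L^2$ scalar product. Since $U'$ and $\dot U$ are linearly
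independent over $\R$ on every interval, the matrix of their scalar products with
$Z_1,Z_2$ is invertible.

\begin{lemma}\label{linest}
Let $\xi\in L^2(\R,H^1_\omega)$, $G\in L^2(\R,L^2_\omega)$ and
$\alpha,\beta\in L^2(\R,\R)$ satisfy
$$
i\xi_t+L\xi=i\alpha U'-i\beta\dot U+G,\qquad
\langle\xi,Z_1\rangle=\langle\xi,Z_2\rangle=0 .
$$
Then $\|\xi\|_{L^2H^1_\omega}+\|\alpha\|_{L^2}+\|\beta\|_{L^2}
\lesssim\|G\|_{L^2L^2_\omega}$.
\end{lemma}

\pf We write the equation as a system for $(\xi_1,\xi_2)=(\xi,\bar\xi)$ and take
the Fourier transform in time, so that $i\p_t$ becomes $\tau\in\R$. It suffices
to prove the estimate for each $\tau$, uniformly. Pairing with $Z_1,Z_2$ gives
$|\alpha|+|\beta|\lesssim\|\xi\|_{L^2_\omega}+\|G\|_{L^2_\omega}$.

\step1 {\it Large $|\tau|$.} For $a'\in\{a,b\}$, the symbol of
$\pm(\tau-iw\p_x)+\p_x^2$ conjugated by $\ex^{a'x}$ has modulus
$\gtrsim|k|+|\tau|^{1/2}$. We split a source in $L^2_\omega$ into its parts on
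$\R_-$ and on $\R_+$, and invert with $a'=a$ and $a'=b$ respectively. These
operators have no kernel in $L^2_\omega$. Thus
$\|\xi\|_{H^1_\omega}+|\tau|^{1/2}\|\xi\|_{L^2_\omega}
\lesssim\|G\|_{L^2_\omega}+\|\xi\|_{L^2_\omega}$, which is enough.

\step2 {\it Bounded $\tau$.} At both infinities, the exponents $z=ik$ of the
homogeneous system solve
$$
(\tau+wk)^2=k^2(k^2+2).
$$
For $\tau=0$, they are $z=0,0,\pm\kappa$. For $\tau\ne0$, there are two real
roots $k$ and a pair $k=\nu\pm i\mu$. The relations between roots and
coefficients give $\mu^2=\kappa^2+3\nu^2+\tau^2/(\nu^2+\mu^2)$, so that
$\mu\ge\kappa$. No exponent has real part $-a$ or $-b$. The estimate therefore
holds with an additional term $\|\xi\|_{L^2(-R,R)}+|\alpha|+|\beta|$, for some
$R$. By compactness, it remains to show that $G=0$ implies
$(\xi,\alpha,\beta)=0$.

At $+\infty$, the solutions of the homogeneous system which lie in $L^2_\omega$
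form a line. It is spanned by the squared eigenfunction (compare \cite{CCH})
$$
\xi_1=\frac{\ex^{zx}}{\kappa+iw}\Big(\kappa\tanh\frac{\kappa x}2-z+\frac\tau z\Big)^2,
\qquad
\xi_2=\frac{\ex^{zx}}{\kappa-iw}\Big(\kappa\tanh\frac{\kappa x}2-z-\frac\tau z\Big)^2,
\qquad\Re z=-\mu,
$$
as one checks by substitution (with $z=-\kappa$ if $\tau=0$). If $\tau\ne0$, the
two squares cannot both tend to $0$ at $-\infty$. Since $\mu>a$, this solution is
not in $L^2_\omega$. If $\tau=0$, it is a multiple of $(U',\bar U')$.

Let $G=0$. If $\tau\ne0$, we subtract from $\xi$ a combination of $U'$ and
$\dot U$ which removes $\alpha$ and $\beta$, and we see that $\xi$ equals this
combination. If $\tau=0$, we pair the equation with $U'$, which is allowed since
$a<\kappa$. As $\langle i\dot U,U'\rangle=-\kappa\ne0$, we get $\beta=0$, and
then $\xi-\alpha\dot U$ is a multiple of $U'$. In both cases the orthogonality
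conditions give $\xi=0$, hence $\alpha=\beta=0$. \carre

\section{The leading wave cannot slow down}\label{force}

Let $\Psi$ have a front $X$ and be normalized as in Proposition~\ref{univ}. For
$|w|\le c_1$, we set $X_w(t)=X(t)-wt$. We say that $\Psi$ is
\emph{$\sigma$-close to $U_w$ at time $t$} if, for some $y_0$ with
$|y_0-X(t)|\le K_0$,
\begin{equation}\label{close}
|\Psi(t,y_0+x)-U_w(x)|\le\sigma\ex^{-2bx}\qquad\text{for all }x\in\R .
\end{equation}

\begin{proposition}\label{repel}
There exist $\sigma,K_1>0$ such that, for $\e$ small, the following holds. Assume
that $\Psi$ is $\sigma$-close to $U_w$ at every time of an interval $I$.\\
$(i)$ If $I=[t_1,t_2]$, then $X_w\le\max(X_w(t_1),X_w(t_2))+K_1$ in $I$.\\
$(ii)$ If $I=\R$ and $X_w$ is bounded, then $\Psi$ is a translate of the
travelling wave $U_w$.
\end{proposition}

\pf We may assume that $I$ is long, since $X$ is Lipschitz.

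\step1 {\it Modulation.} The implicit function theorem gives $\mathcal C^1$
functions $y$ and $c$ such that
$$
\Psi(t,y(t)+x)=U_{c(t)}(x)+\xi(t,x),\qquad
\langle\xi,Z_1\rangle=\langle\xi,Z_2\rangle=0 .
$$
From now on $x$ is measured from $y(t)$, and $\kappa=\kappa(c(t))$. With
$\alpha=\dot y-c$, we have
\begin{equation}\label{eqxi}
i\xi_t-i\dot y\xi_x+\xi_{xx}+g(U_c+\xi)-g(U_c)=i\alpha U_c'-i\dot c\,\p_cU_c .
\end{equation}
Moreover $|\xi|\lesssim\sigma\ex^{-2bx}$ and
$|c-w|+|\alpha|+|\dot c|\lesssim\sigma$. We define
$$
\BN(t)=\|\xi\|^2_{H^1_\omega}+\alpha^2+\dot c^2,\qquad
\BD(t)=\sup_{x\le0}\ex^{\kappa x}|\xi|^2\lesssim\sigma^2 .
$$
The function $\BN$ is bounded, by Proposition~\ref{univ}.

\step2 {\it The radiation is of higher order than $\BD$.} The nonlinear part of
$g(U_c+\xi)-g(U_c)$ is $O(|\xi|^2(1+|\xi|)^{3/2})$. For $x\ge0$, this is
$O(\sigma|\xi|)$. For $x\le0$, it is
$O(\sigma^{1/2}\BD^{3/4}\ex^{-3\kappa x/4-4bx})$, and $a>3\kappa/4+4b$. Hence
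\eqref{eqxi} has the form of Lemma~\ref{linest}, with $\beta=\dot c$ and
\begin{equation}\label{source}
\|G\|^2_{L^2_\omega}\le o(1)\,\BN+K\sigma\BD^{3/2},
\end{equation}
where $o(1)\to0$ as $(\sigma,\e)\to0$. We apply the lemma to $\varpi\xi$, with
$\varpi(s)=\ex^{-\gamma'|t-s|/2}\min(1,{\rm dist}(s,\R\setminus I))$,
$\gamma'\in\{\gamma,2\gamma\}$, and $\gamma>0$ small and fixed. The derivative of
the exponential is absorbed, and that of the cutoff is estimated with
$\|\xi\|_{L^2_\omega}\lesssim\sigma$. In particular, $\BN$ has integral
$O(\sigma^2)$ over unit intervals at distance $\ge1$ from $\p I$. After
shortening $I$ by at most $2$ at each end, we may thus assume that
$\BN\lesssim\sigma^2$ on $\p I$ and that, for all $t\in\R$,
\begin{equation}\label{damp}
\int_I\ex^{-\gamma'|t-s|}\BN(s)\,ds\lesssim
\sigma\int_I\ex^{-\gamma'|t-s|}\BD(s)^{3/2}ds+\sigma^2\BE(t)^{\gamma'/\gamma}.
\end{equation}
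Here $\BE(t)=\ex^{-\gamma\,{\rm dist}(t,\p I)}$, and $\BE=0$ if $I=\R$.

We extend $\BN$ and $\BD$ by zero outside $I$. Let
$\Gamma(t)=\frac\gamma2\ex^{-\gamma|t|}$ and $\bar\BD=\Gamma*\BD$, so that
$\bar\BD(s)\le\ex^{\gamma|t-s|}\bar\BD(t)$. By \eqref{point}, $\BD^{1/2}$ is
H\"older continuous in $I$ with exponent $1/2$. Hence $\BD^2\lesssim\bar\BD$ and
$\BD^{3/2}\lesssim\BD\,\bar\BD^{1/4}$. For $\gamma'=2\gamma$, the right-hand side
of \eqref{damp} is therefore $\lesssim\sigma\bar\BD^{5/4}+\sigma^2\BE^2$. By the
Cauchy--Schwarz inequality, $\Gamma*\BN^{1/2}$ is bounded by a multiple of the
convolution of $\Gamma$ with the square root of the left-hand side. Using
\eqref{damp} with both values of $\gamma'$, we conclude that
\begin{equation}\label{damp2}
\Gamma*\BN\lesssim\sigma\bar\BD+\sigma^2\BE,\qquad
\Gamma*\BN^{1/2}\lesssim r:=\sigma^{1/2}\bar\BD^{5/8}+\sigma\BE^{1/2}.
\end{equation}

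\step3 {\it The force.} The momentum density is not defined where $\Psi$
vanishes, so we linearize it behind the wave. Let $Q=(\eta,j)$. We regard $m$,
$J_0$, $H$ and $N=(j^2+\eta_x^2)/\varrho+2\Pi$ as functions of $(Q,\eta_x)$. For
$|x|\ge1$, the index ``lin'' denotes the Taylor polynomial of order one at the
travelling wave $U_c$, and ``rem'' denotes the remainder. Thus
$m_\lin=m_c+\nabla m_c\cdot(Q-Q_c)$, and the second component of $\nabla m_c$ is
$B_c=\eta_c/(2\varrho_c)$.

The law $m_t+J_x=0$ is the product of \eqref{hydro} with $\nabla m$. We linearize
this algebraic identity at $Q_c$, where the fluxes in \eqref{hydro} equal $cQ_c$
and $J=cm_c$. The only nonlinear term in \eqref{hydro} is $N$. In the frame of
$y(t)$, we therefore obtain
\begin{equation}\label{linmom}
\p_tm_\lin+\p_x(J_\lin-\dot y\,m_\lin)=-B_c\,\p_xN_\rem
+\big[(\dot c\,\p_c-\alpha\p_x)\nabla m_c\big]\cdot(Q-Q_c).
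\end{equation}
This holds across the zeros of $\Psi$, and a direct computation gives
$$
N_\rem=4\Big|\xi_x-\frac{U_c'}{U_c}\xi\Big|^2+2\Pi_\rem .
$$
Fix $L_0\ge K_0+2$ large. Then $\Pi_\rem\ge0$ for $|x|\ge L_0$. Indeed, $\Pi$ is
convex for $|\eta|\le1/2$, while $\Pi\gtrsim|\eta|$ elsewhere and $\Pi(\varrho_c)$,
$\Pi'(\varrho_c)$ are small. Let $\chi(x)=\theta(-x-L_0)$ and
\begin{equation}\label{defP}
\BP(t)=\int(1-\chi)m+\int\chi\,m_\lin .
\end{equation}
The first integral is understood as after \eqref{mom}, with the phase
$\arg U_c+\arg(1+\xi/U_c)$. For $x\le-L_0$, we have
$|Q-Q_c|\lesssim\ex^{-2bx}(|\xi|+|\xi_x|)$, and $\kappa-2b>a$. Hence
\begin{equation}\label{PP}
\BP=P(c)+O(\BN^{1/2}).
\end{equation}
By \eqref{mom} and \eqref{linmom},
$$
\dot\BP=-\int\chi'(J_\rem-\dot y\,m_\rem)+\int(\chi B_c)'N_\rem
+\int\chi\big[(\dot c\,\p_c-\alpha\p_x)\nabla m_c\big]\cdot(Q-Q_c).
$$
The terms containing $\chi'$ are local and quadratic, so they are $O(\BN)$. So is
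the last integral, because the bracket is $O(\BN^{1/2}|x|\ex^{\kappa x})$. For
$x\le-L_0$, we have $-B_c'\approx\ex^{\kappa x}$ and
$N_\rem\ge2|\xi_x|^2-K\ex^{2\kappa x}|\xi|^2$. Finally, the Cauchy--Schwarz
inequality gives $\BD\lesssim\int\chi\ex^{\kappa x}|\xi_x|^2+\BN$. Therefore
\begin{equation}\label{push}
\dot\BP\le-\BD/K+K\BN .
\end{equation}

\step4 {\it A monotone speed.} We extend $\BP$ and $c$ by constants outside $I$,
and $y$ by $\dot y=c$. Let $t_m$ be the midpoint of $I$ (any point if $I=\R$), and
$$
u=\Gamma*(P(w)-\BP)+K_3\sigma^2\int_{t_m}^t\BE .
$$
By \eqref{push} and \eqref{damp2}, if $\sigma$ is small and $K_3$ is large, then
$\dot u\gtrsim\bar\BD$ in $I$. Note that $|\int_{t_m}^t\BE|\lesssim\BE(t)$ in $I$
and that $|\Gamma*c-c|\lesssim\Gamma*|\dot c|$. By \eqref{PP} and \eqref{damp2},
we get in $I$
$$
u=P(w)-P(c)+O(r),\qquad\frac d{dt}(\Gamma*y)=c+O(r).
$$
In particular $u$ is bounded. Since $-P'\approx1$, it follows that
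$\frac d{dt}(\Gamma*y)-w=\lambda(t)u+O(r)$ with $\lambda(t)\approx1$. Now
$$
\bar\BD^{5/8}\lesssim\dot u^{5/8}\le|u|+\dot u\,|u|^{-3/5}
$$
where $u\ne0$, and $\dot u=0$ almost everywhere on $\{u=0\}$. As $u$ is monotone
and bounded, $\int_I\dot u|u|^{-3/5}\lesssim1$. Also $\int\BE^{1/2}\lesssim1$ and
$|\Gamma*y-X|\lesssim1$ in $I$. For $\sigma$ small, we deduce that
$$
X_w=Y+O(1)\quad\text{in }I,\qquad\dot Y=\tilde\lambda(t)u,\qquad
\tilde\lambda(t)\approx1 .
$$
Since $u$ is nondecreasing, $Y$ attains its maximum at an endpoint. This proves
$(i)$. If $I=\R$ and $X_w$ is bounded, then $u=0$. Hence $\BD=0$, and $\BN=0$ by
\eqref{damp2}. So $\xi=0$, $c$ is constant and $\dot y=c=w$, which proves
$(ii)$. \carre

\section{Proof of Theorem \ref{main} and Corollary \ref{attract}}

\begin{lemma}\label{flat}
Given $R,\sigma>0$, there exists $T>0$ such that, for $\e$ small, the following
holds. If $\Psi$ has a front, $|w|\le c_1$ and $X_w(s)\le X_w(t)+R$ for
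$|s-t|\le T$, then $\Psi$ is $\sigma$-close to $U_w$ at time $t$.
\end{lemma}

\pf Otherwise, there are counterexamples with $\e_n\to0$, $T_n\to+\infty$,
$w_n\to w$, $t=0$ and $X_n(0)=0$. By Proposition~\ref{univ}, a subsequence of
$(\Psi_n,X_n)$ converges locally uniformly to $(\Psi,X)$. The limit solves the
Gross--Pitaevskii equation and satisfies \eqref{univest}, (F1), (F3) and
$X(t)\le wt+R$. Proposition~\ref{GP} thus applies to $\Psi(t,x+wt)$.

By (F3) with $\ell$ large, there is $s$ such that $X(s)=c_2|s|$ and
$|\eta(s,X(s))|\ge\delta$. Hence $\Psi$ is not constant, and
$\Psi=U_w^0(x-wt-y_0)$ with $c_2|s|-ws-y_0\le K_0-1$. By (F1), $y_0\le0$.
Therefore $|y_0|\le K_0-1$. For $n$ large, \eqref{close} follows from the local
uniform convergence and from \eqref{point}, used with the exponent $b_1$ on the
right and $b$ on the left. This is a contradiction. \carre

\begin{proposition}\label{convex}
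There exists $K_2$ such that, for $\e$ small, every solution with a front has the
following properties.\\
$(i)$ For $|w|\le c_1$ and $t_1<t<t_2$, we have
$X_w(t)\le\max(X_w(t_1),X_w(t_2))+K_2$.\\
$(ii)$ If $|c|<c_1$ and $X(t)\le ct+o(|t|)$ as $|t|\to+\infty$, then
$\Psi=\ex^{i\phi_0}U_c(x-ct-y_0)$ with $|y_0-X(0)|\le K_0-1$.
\end{proposition}

\pf Let $\sigma$ and $K_1$ be given by Proposition~\ref{repel}. Let $R=K_1+1$,
let $T$ be given by Lemma~\ref{flat}, and let $K_2=R+3T$. Suppose that $(i)$
fails, and let $t$ be a point of maximum of $X_w$ in $[t_1,t_2]$. Let $I$ be the
component of $\{X_w\ge X_w(t)-R\}$ which contains $t$. As $X_w$ is
$3$-Lipschitz, $I$ is at distance at least $T$ from $t_1$ and $t_2$. By
Lemma~\ref{flat}, $\Psi$ is $\sigma$-close to $U_w$ throughout $I$.
Proposition~\ref{repel} then gives $R\le K_1$, which is absurd.

For $(ii)$, we apply $(i)$ with $w>c$ and let $t_2\to+\infty$, then $w\to c$.
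This gives $X_c(t)\le X_c(t_1)+K_2$ for $t>t_1$. Taking $w<c$ and
$t_1\to-\infty$ gives the same inequality with the order of the times reversed.
The oscillation of $X_c$ on $\R$ is thus at most $K_2$. We decrease $\e$ once
more, so that Lemma~\ref{flat} applies with $R=K_2$. Then $\Psi$ is
$\sigma$-close to $U_c$ at all times, and Proposition~\ref{repel}~$(ii)$ shows
that it is a travelling wave. The bound on $y_0$ follows from (F1) and (F3) as in
Lemma~\ref{flat}. \carre

\noindent{\bf Proof of Theorem \ref{main}.} Combine Lemma~\ref{front} with
Proposition~\ref{convex}~$(ii)$. \carre

In what follows, $f$ is fixed. A finite energy solution is bounded and uniformly
H\"older continuous in $\R^2$. Any sequence of its translates has therefore a
subsequence which converges locally uniformly, with weak convergence of $\Psi_x$
in $L^2$ at each time. The limit is a weak solution with bounded energy. Its
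increments in time lie in $L^2$, so Gronwall's lemma shows that it is the
solution given by the Cauchy theory. In particular, its energy is conserved.

\medskip
\noindent{\bf Proof of Corollary \ref{attract}.} Consider the limits, as
$t_n\to+\infty$, of the pairs
$\big(\Psi(t_n+\cdot,x(t_n)+\cdot),\,x(t_n+\cdot)-x(t_n)\big)$. They form a
compact set, invariant under the corresponding time shifts. The energy is lower
semicontinuous on this set, so its minimizers form a nonempty compact invariant
subset $\mathcal M$. No energy is lost in a limit of elements of $\mathcal M$.
Hence each $(\tilde\Psi,\tilde x)\in\mathcal M$ satisfies
$$
\lim_{R\to+\infty}\sup_{t\in\R}\int_{|x-\tilde x(t)|\ge R}\tilde e(t,x)\,dx=0 .
$$
Choose an ergodic invariant measure on $\mathcal M$. By Birkhoff's theorem, there
is $c\in[-c_0,c_0]$ such that $\tilde x(t)/t\to c$ as $t\to\pm\infty$, for almost
every element. Theorem~\ref{main} applies to such an element. The last assertion
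of the corollary is clear. \carre

\section{Decomposition in the cone: proof of Theorem \ref{resol}}

We extract the travelling waves one after the other, starting from the region
where $\Psi$ is small. A \emph{wall} is a $\mathcal C^1$ path $z$ such that, as
$t\to+\infty$, $\dot z\to v$ for some $|v|<c_1$, $\eta(t,z(t)+\cdot)\to0$ locally
uniformly, and the improper integral
$$
M(t)=-\int_t^{+\infty}\!\!\int\theta'(x-z)(J-\dot zm)\,dx\,ds
$$
converges. We write $\theta_z=\theta(x-z(t))$.

\step1 {\it A first wall.} Let $v=(v_1+v_2)/2$. We apply \eqref{mom} to the
weight $\Phi(x-vt)$, modified in unit intervals at the edges of $[v_1t,v_2t]$ so
as to equal $0$ on the left and $1$ on the right. The errors at the edges decay
exponentially in $t$. By the second condition in \eqref{quiet}, $\int Wm$ is
bounded. The first condition and \eqref{pos} then give
$\int_0^\infty\int_{|x-vt|\le R}e<+\infty$ for every $R$. Since $\eta$ is
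uniformly continuous, $z(t)=vt$ is a wall. Likewise, $-vt$ is a wall for
$\Psi(t,-x)$.

\step2 {\it The front behind a wall.} Let $z$ be a wall and let $t_0$ be large.
We define $X$ by \eqref{defX}, where the supremum is now taken over the points
with $s\ge t_0$ and $x\le z(s)$, together with $(t_0,z(t_0))$. Then
$z-X\to+\infty$ and $X(t)\ge-c_2t-O(1)$. For large $t$, we have $|\eta|\le\delta$
in $[X(t),z(t)+1]$. For a weight $W$ which vanishes on the left of $X$, let
$$
p_W(t)=M(t)+\int W(1-\theta_z)m .
$$
By \eqref{mom},
\begin{equation}\label{pW}
\dot p_W=\int(1-\theta_z)(W_xJ+W_tm)+\int(1-W)\theta'(x-z)(J-\dot zm).
\end{equation}
Take $W$ as in \eqref{V}, with $X(t_*)+R\le x_*\le z(t_*)-2R'$. Let $t_-<t_*<t_+$
be the times at which $x_*+c_3|t-t_*|=z(t)-R'$. Since $c_3>c_2$, we have
$t_-\to+\infty$ as $t_*\to+\infty$. For fixed $R'$, it follows that
$p_W(t_\pm)\to0$. On $[t_-,t_+]$, $p_W$ satisfies \eqref{kato}, with $e$
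multiplied by $1-\theta_z$, up to terms supported in $[z,z+1]$. The time integral
of these terms is at most $K_E\ex^{-b_0R'}$. Therefore, as $t_*\to+\infty$,
$$
|p_W(t_*)|+\int_{t_*-3}^{t_*+3}\int_{x_*}^{x_*+1}e
\le K\ex^{-b_0R}+K_E\ex^{-b_0R'}+o(1).
$$
This has three consequences.

(a) Every limit of $\big(\Psi(t_n+\cdot,X(t_n)+\cdot),\,X(t_n+\cdot)-X(t_n)\big)$,
with $t_n\to+\infty$, is a solution with a front. We call it a \emph{limit profile}.

(b) $\sup_{X(t)+R\le x\le z(t)}|\eta(t,x)|\to0$ as $R,t\to+\infty$.

(c) For $W_R=\theta(x-X)\Phi(x-X-R)$, we have
$\limsup_{t\to+\infty}|p_{W_R}(t)|\lesssim\ex^{-b_0R}$.

\step3 {\it No slow deceleration.} Let $|w|<c_1$ with $w\ne v$. We claim that
there exists $\sigma_1>0$ for which the following is impossible. There are
intervals $I_n=[t_n,t_n']$, with $t_n\to+\infty$, such that:

$(\alpha)$ at each time of $[t_n-1,t_n'+1]$, for some $\phi_0$ and some $y_0$
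with $|y_0-X(t)|\le K_0$, we have
$|\ex^{-i\phi_0}\Psi(t,y_0+x)-U_w(x)|\le\sigma_1$ for $|x|\le1/\sigma_1$;

$(\beta)$ the limit profiles at $t_n$ and at $t_n'$ are travelling waves, with
speeds $w_+$ and $w_-<w_+$ respectively.

We adapt section~\ref{force}. We choose $L_1$ large, then $\sigma$ small, then
$\sigma_1$ small. Since $\Psi$ is bounded, $(\alpha)$ implies \eqref{close} for
$x\le L_1+2$, up to a phase factor. We write
$\Psi(t,y+x)=\ex^{i\vartheta(t)}(U_c+\xi)$, with the third condition
$\Im\int\theta'(x-L_1)\xi=0$. This adds $\dot\vartheta(U_c+\xi)$ to the
right-hand side of \eqref{eqxi}. Let
$$
\tilde\xi=(1-\theta(x-L_1))\xi,\qquad
\BN=\|\tilde\xi\|_{H^1_\omega}^2+\alpha^2+\dot c^2,\qquad
W=\theta(x-L_0)\Phi(x-L_1),
$$
$$
h=\int\theta(x-L_0)(1-\theta_z)\Phi'(x-L_1)\big(|Q-Q_c|^2+|\eta_x-\eta_c'|^2\big).
$$
The third condition and Poincar\'e's inequality for the phase give
$\|\xi\|^2_{H^1(L_1,L_1+1)}\lesssim h$. Differentiating this condition gives
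$$
|\dot\vartheta|\lesssim\|\xi\|_{L^2(L_1,L_1+1)}+\ex^{-\kappa L_1/2}(|\alpha|+|\dot c|).
$$
In particular, $\alpha$, $\dot c$ and $\dot\vartheta$ are still $O(\sigma)$. The
function $\tilde\xi$ solves an equation of the form of Lemma~\ref{linest}. Its
source satisfies \eqref{source}, with the additional terms
$K\ex^{2bL_1}h+K\ex^{(2b-\kappa)L_1}\BN$. Let $\varpi$ equal $1$ on $I_n$, vanish
outside $[t_n-1,t_n'+1]$, and be affine in between. By $(\beta)$,
$\tilde\xi\to0$ in $L^2_\omega$ on the support of $\varpi'$. Hence, as $n\to+\infty$,
\begin{equation}\label{one}
\int\varpi^2\BN\lesssim\sigma\int\varpi^2\BD+\ex^{2bL_1}\int\varpi^2h+o(1).
\end{equation}

To estimate $h$, let $\BK=p_W-\int W(1-\theta_z)m_\lin$. We compute $\dot\BK$
from \eqref{pW} and \eqref{linmom}. The main term is the integral of
$(1-\theta_z)W_x(J_\rem-\dot y\,m_\rem)$. By the remark after \eqref{pos}, it is
at least $h/K$, up to terms coming from the cutoffs. The cutoff at $L_0$
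contributes $O(\ex^{-b_0L_1}\BN)$, and the cutoff at the wall contributes
$O(\ex^{-b_0(z-y)})$, with a constant depending on $E$ and $L_1$. Since
$W\ex^{-\kappa x}\lesssim\ex^{-\kappa L_0/2}\theta(x-L_0)\Phi'(x-L_1)$, the term
containing $(WB_c)'N_\rem$ is absorbed for $L_0$ large. The last term of
\eqref{linmom} contributes $O(\ex^{-b_0L_1/2}\BN^{1/2}h^{1/2})$. Thus
$$
\dot\BK\ge h/K-K\ex^{-b_0L_1}\BN-K_{E,L_1}\ex^{-b_0(z-y)} .
$$
For $\sigma$ small and $n$ large, $|\dot z-\dot y|\ge|v-w|/2$. As
$z-y\to+\infty$, the integral of the last term tends to $0$. By $(\beta)$ and
(c), $\BK\to0$ on the support of $\varpi'$. Hence
$\int\varpi^2h\lesssim\ex^{-b_0L_1}\int\varpi^2\BN+o(1)$. Since $2b<b_0$,
\eqref{one} becomes, for $L_1$ large,
$$
\int\varpi^2\BN\lesssim\sigma\int\varpi^2\BD+o(1).
$$

Finally, we define $\BP$ by \eqref{defP}, with $\int\theta(x-L_0)m$ replaced by
$p_{\theta(x-L_0)}$. By \eqref{pW}, the formula for $\dot\BP$ is unchanged, so
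\eqref{push} holds. It follows that $\int\varpi^2\dot\BP\le o(1)$. By $(\beta)$
and (c), $\BP$ tends to $P(w_+)$ on $[t_n-1,t_n]$ and to $P(w_-)$ on
$[t_n',t_n'+1]$. Hence $P(w_-)\le P(w_+)$. This is impossible, because $P$ is
decreasing.

\step4 {\it The front has an asymptotic speed.} Let
$S_\ell(t)=(X(t+\ell)-X(t))/\ell$. By subadditivity, the following limits exist:
$$
v^+=\lim_{\ell\to+\infty}\limsup_{t\to+\infty}S_\ell(t),\qquad
v^-=\lim_{\ell\to+\infty}\liminf_{t\to+\infty}S_\ell(t)\le v .
$$
Assume that $v^+>-c_1$. We claim that $v^-=v^+$. Otherwise, choose
$w\in(v^-,v^+)$ with $|w|<c_1$ and $w\ne v$, and let $\mu>0$ be small. For every
large $\ell$, there are arbitrarily large times $s<s'$ such that
$$
S_\ell(s)=w+\mu,\qquad S_\ell(s')=w-\mu,\qquad|S_\ell-w|\le\mu\ \text{ in }[s,s'].
$$
By (a) and compactness, $X$ satisfies Proposition~\ref{convex}~$(i)$, with the
constant $K_2+1$, on all late intervals of length at most $2\ell$. If
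$\mu\ell>K_2+1$, this forces $s'\ge s+\ell$, since otherwise the inequality would
fail on $[s,s'+\ell]$. It also shows that $X$ exceeds its chords of length $\ell$
by at most $K_2+1$. For $t\in[s+\ell,s']$ and $0\le\tau\le\ell$, we thus have
$$
X(t+\tau)\le X(t)+S_\ell(t)\tau+K_2+1,\qquad
X(t-\tau)\le X(t)-S_\ell(t-\ell)\tau+K_2+1 .
$$
Take $\ell_n\to+\infty$, corresponding times $s_n,s_n'$ tending to $+\infty$ fast
enough, and $I_n=[s_n+\ell_n,s_n']$. The front of a limit profile at the left end
of $I_n$ lies below a line of slope $w+\mu$. At the right end, it lies below a
line of slope $w-\mu$. After extraction, Proposition~\ref{convex}~$(ii)$ gives
$(\beta)$ with $w_\pm=w\pm\mu$.

Moreover, $(\alpha)$ holds for $\mu$ small and $n$ large. If not, letting
$\mu\to0$, we would find a limit profile which violates $(\alpha)$ and whose
front lies below a line of slope $w$. This contradicts
Proposition~\ref{convex}~$(ii)$. We have reached the situation excluded in
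Step~3, and the claim is proved.

\step5 {\it Induction.} If $v^+\le-c_1$, then $X(t)\le-c_1t+o(t)$. By (b),
$\eta\to0$ uniformly in $[-c_0t,z(t)]$, and we stop.

Otherwise, let $v'=v^\pm\in(-c_1,v]$. The front of every limit profile is
$v't+o(|t|)$. By Proposition~\ref{convex}~$(ii)$, every limit profile is a
travelling wave of speed $v'$. There is therefore a path $y$, at bounded distance
from $X$, such that $\Psi(t,y(t)+\cdot)\to U_{v'}$ locally uniformly up to a
phase factor. Moreover $y(t+s)-y(t)\to v's$ locally uniformly in $s$. After
mollification, $y$ is $\mathcal C^1$ and $\dot y\to v'$.

Let $z'=y-r$, where $r(t)\to+\infty$ slowly enough and $\dot r\to0$. Then
$\eta(t,z'(t)+\cdot)\to0$ locally uniformly. By (b),
$\eta-\eta_{v'}(\cdot-y)\to0$ uniformly in $[z',z]$. By \eqref{mom}, the
continuous function $M+\int(\theta_{z'}-\theta_z)m$ is a primitive of the flux
$\int\theta'(x-z')(J-\dot z'm)$. By (c), it converges to $P(v')$ modulo $2\pi$,
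hence it converges in $\R$. So $z'$ is a wall, and we go back to Step~2.

The waves found in this way move away from each other, and each of them carries
an energy bounded from below. The process thus stops after finitely many steps.
Applying the same argument to $\Psi(t,-x)$ completes the proof. \carre

\section{About the remaining cases}\label{open}

Three restrictions remain in our results.

First, $f$ must be close to $f_0$. The essential use of this assumption is
Proposition~\ref{GP}, for which we have no proof without integrability. The
defocusing quintic equation, for instance, is not covered. If $f$ is close to
$f_0$ only on a bounded range of densities, as for the cubic--quintic equation
with a small quintic term, one may modify $f$ outside this range. The theorems
then apply to all the solutions whose density stays in that range, whatever their
energy.

Second, $\e$ depends on $c_0$, and we say nothing about speeds $|c|>c_0$. For
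sonic and supersonic speeds, \eqref{pos} fails, since some radiation travels
along with the solution.

Third, Theorem~\ref{resol} is conditional. Each zero of $\Psi$ can change the
momentum on one side of a wall by $2\pi$. We cannot exclude that radiation
refocuses infinitely often outside the cone and creates infinitely many such
zeros, and this is the reason for \eqref{quiet}. Theorem~\ref{main} and its two
corollaries need no assumption of this kind.

\begin{thebibliography}{99}\small
\bibitem{AC} M.~A.~Alejo and A.~J.~Corcho, On the nonexistence of NLS breathers.
arXiv:2408.09862.
\bibitem{Be} J.~Berthoumieu, Asymptotic stability of travelling waves for general
nonlinear Schr\"odinger equations with non-zero condition at infinity.
arXiv:2504.03547.
\bibitem{BGSS} F.~B\'ethuel, P.~Gravejat, J.-C.~Saut and D.~Smets, Orbital
stability of the black soliton for the Gross--Pitaevskii equation.
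{\it Indiana Univ. Math. J.} 57 (2008).
\bibitem{BGS1} F.~B\'ethuel, P.~Gravejat and D.~Smets, Stability in the energy
space for chains of solitons of the one-dimensional Gross--Pitaevskii equation.
{\it Ann. Inst. Fourier} 64 (2014).
\bibitem{BGS2} F.~B\'ethuel, P.~Gravejat and D.~Smets, Asymptotic stability in
the energy space for dark solitons of the Gross--Pitaevskii equation.
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).
\bibitem{CCH} X.-J.~Chen, Z.-D.~Chen and N.-N.~Huang, A direct perturbation
theory for dark solitons based on a complete set of the squared Jost solutions.
{\it J. Phys. A} 31 (1998).
\bibitem{Ch} D.~Chiron, Stability and instability for subsonic traveling waves of
the nonlinear Schr\"odinger equation in dimension one. {\it Anal. PDE} 6 (2013).
\bibitem{CJ} S.~Cuccagna and R.~Jenkins, On the asymptotic stability of
$N$-soliton solutions of the defocusing nonlinear Schr\"odinger equation.
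{\it Comm. Math. Phys.} 343 (2016).
\bibitem{DKM} T.~Duyckaerts, C.~Kenig and F.~Merle, Classification of radial
solutions of the focusing, energy-critical wave equation.
{\it Camb. J. Math.} 1 (2013).
\bibitem{FLLZ} J.~Fillman, L.~Li, M.~Luki\'c and Q.~Zhou, Almost periodic
solutions of the cubic defocusing nonlinear Schr\"odinger equation.
arXiv:2508.01132.
\bibitem{Fr} X.~Friederich, Non dispersive solutions of the generalized KdV
equations are typically multi-solitons. arXiv:2007.01577.
\bibitem{Ga} C.~Gallo, Schr\"odinger group on Zhidkov spaces.
{\it Adv. Differential Equations} 9 (2004).
\bibitem{GS} P.~Gravejat and D.~Smets, Asymptotic stability of the black soliton
for the Gross--Pitaevskii equation. {\it Proc. Lond. Math. Soc.} 111 (2015).
\bibitem{HM} J.~Holmer and N.~Malik, Direct virial estimates and asymptotic
stability of gray solitons. arXiv:2611.40174.
\bibitem{HZ} J.~Holmer and K.~Z.~Zhang, Modified scattering and asymptotic
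stability of dark solitons for the Gross--Pitaevskii equation. arXiv:2612.51180.
\bibitem{KK} Y.~S.~Kivshar and W.~Kr\'olikowski, Lagrangian approach for dark
solitons. {\it Opt. Commun.} 114 (1995).
\bibitem{KM} M.~Kowalczyk and Y.~Martel, A new proof of a Liouville theorem for
the one dimensional Gross--Pitaevskii equation. arXiv:2507.03966.
\bibitem{Li} M.~J.~Lighthill, On sound generated aerodynamically. I.
{\it Proc. Roy. Soc. London A} 211 (1952).
\bibitem{Lin} Z.~Lin, Stability and instability of traveling solitonic bubbles.
{\it Adv. Differential Equations} 7 (2002).
\bibitem{MM} Y.~Martel and F.~Merle, Asymptotic stability of solitons for
subcritical generalized KdV equations. {\it Arch. Ration. Mech. Anal.} 157 (2001).
\bibitem{MP} E.~Mitidieri and S.~I.~Pohozaev, A priori estimates and blow-up of
solutions to nonlinear partial differential equations and inequalities.
{\it Proc. Steklov Inst. Math.} 234 (2001).
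\bibitem{PW} R.~L.~Pego and M.~I.~Weinstein, Asymptotic stability of solitary
waves. {\it Comm. Math. Phys.} 164 (1994).
\bibitem{Re} C.~Remling, The absolutely continuous spectrum of one-dimensional
Schr\"odinger operators. {\it Math. Phys. Anal. Geom.} 10 (2007).
\bibitem{ZS} V.~E.~Zakharov and A.~B.~Shabat, Interaction between solitons in a
stable medium. {\it Sov. Phys. JETP} 37 (1973).
\end{thebibliography}
\end{document}
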